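\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{rmk}{Remark}
\newtheorem{prp}{Proposition}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\kk}{{\bf k}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\MM}{{\mathfrak M}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\p}{{\mathfrak p}}

\title{Hecke correspondences, rational curves on moduli of bundles and the Cohen--Jones--Segal conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

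\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rational curves and double loop spaces}

Let $X$ be a smooth complex Fano variety with $\op{Pic}X\simeq\Z$. For a positive integer $e$ there are two spaces of maps of degree $e$ from $\PP^1=S^2$ to $X$:

a) the scheme $\op{Rat}_e(X)$ of algebraic maps;

b) the space $\op{Map}_e(S^2,X)$ of continuous maps.

Segal \cite{Se} discovered that for projective space the first approximates the second, in a range of degrees which grows with $e$. His theorem was extended to Grassmannians \cite{Ki}, flag varieties \cite{BHMM}, toric varieties \cite{Gu} and other varieties with a dense orbit of a solvable group \cite{BHM}. Cohen, Jones and Segal \cite{CJS} proposed that it reflects a general principle. Much less is known without a large symmetry group. Browning and Sawin \cite{BS} studied affine hypersurfaces of very low degree by the circle method. Das and Tosteson \cite{DT} treated blow-ups of projective spaces at points. Das, Lehmann, Tanimoto and Tosteson \cite{DLTT} treat quartic del Pezzo surfaces and discuss the general expectation for Fano varieties, which is a topological counterpart of Manin's conjecture.

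As in Manin's conjecture, one has to reckon with accumulating maps. For example, on a threefold of index two the multiple covers of lines form a family of the expected dimension in every degree. We discard such maps by a condition of freeness (compare \cite{Pe}).

\begin{defn}
A map $f:\PP^1\to X$ is called $m$-free if all summands of $f^*T_X$ have degree at least $m$. Such maps form an open subscheme $\op{Rat}^m_e(X)\subset\op{Rat}_e(X)$, smooth for $m\ge0$. For $y\in X$ we denote by $\op{Rat}^m_e(X,y)$ and $\Omega^2_e(X,y)$ the spaces of $m$-free and of continuous maps of degree $e$ with $f(\infty)=y$.
\end{defn}

We understand the Cohen--Jones--Segal conjecture in the following homological form.

\begin{conj}
Fix $K$. If $m$ is large enough, and $e$ is large enough with respect to $m$, then the inclusions
$$\op{Rat}^m_e(X)\to\op{Map}_e(S^2,X)\,,\qquad \op{Rat}^m_e(X,y)\to\Omega^2_e(X,y)$$
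induce isomorphisms on $H_i(\bullet,\Z)$ for all $i\le K$.
\end{conj}

\subsection{The case of moduli spaces of bundles}

Let $C$ be a smooth projective curve of genus $g\ge2$. Fix $r\ge2$ and a line bundle $L$ on $C$ of degree $d$ prime to $r$. We denote by $N$ the moduli space of stable bundles of rank $r$ with determinant $L$. It is a Fano variety of dimension $(r^2-1)(g-1)$, with Picard group $\Z$ and index two \cite{Ra}. It has no vector fields and its third Betti number is $2g$ (see \cite{NR2}).

Castravet \cite{Ca} for $r=2$, and Mustopa and Teixidor i Bigas \cite{MT} in general, studied the components of $\op{Rat}_e(N)$. They found one unobstructed component and, in many degrees, further obstructed ones. As far as we know, the higher homology of these spaces has not been determined.

\begin{thm}\label{main}
Conjecture 1 holds for $N$, for all $g\ge2$ and all coprime $r,d$. One can take any $m\ge K+\dim N+2$, and the bound on $e$ does not depend on $y$.
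\end{thm}

Since the components of $\Omega^2N$ are homotopy equivalent to each other, it follows that $H_i(\op{Rat}^m_e(N,y),\Z)$ does not depend on $e$ for large $e$. For $g=r=2$ the varieties $N$ are exactly the smooth intersections of two quadrics in $\PP^5$ (see \cite{NR1}).

\begin{cor}
Conjecture 1 holds for every smooth intersection of two quadrics in $\PP^5$.
\end{cor}

\begin{rmk}
Our bound on $e$ is not explicit. We prove nothing about homotopy groups, nor about the whole scheme $\op{Rat}_e(N)$ with its obstructed components.
\end{rmk}

\subsection{Equidistribution}

A rational curve on $N$ is a bundle $E$ on $S=\PP^1\times C$ which is stable on every fibre $C_t=\{t\}\times C$. Without the stability condition the comparison with topology is a problem of Atiyah--Jones type, of the kind solved for $SU(2)$ on ruled surfaces by Hurtubise and Milgram \cite{HM}. The stability condition removes a discriminant. By the method of Vassiliev \cite{Va}, its effect is controlled by the restriction maps
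$$E\mapsto(E|_{C_{t_1}},\dots,E|_{C_{t_j}})\,.$$
We need to know that for every $j$ such a map behaves like a fibration in low degrees. In the linear situations where the method is usually applied this holds because the maps are linear. Here they are not.

The substitute for linearity is a Hecke correspondence along a ruling $\PP^1\times\{x\}$. It modifies the $j$ restrictions simultaneously, in directions which are strongly correlated. Nevertheless, the correspondence connects any two configurations. We deduce that the associated functor raises by one the perverse degree of everything except constant sheaves. After sufficiently many modifications only constants are left in low degrees. This is a geometric analogue of the way in which a spectral gap gives equidistribution of Hecke points (see \cite{COU}).

\subsection{Content of the paper}

Section 2 contains the estimates of codimension for bundles on $S$. In Section 3 we prove a comparison principle for complements of discriminants and use it to find the homology of the stack of bundles on $S$ in low degrees. Section 4 is devoted to Hecke correspondences and the equidistribution theorem. In Section 5 we put these results together.

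\section{Bundles on the ruled surface}

\subsection{Stacks and their homotopy types}

We work with smooth algebraic stacks over $\C$, in the classical topology. We call a map a {\it $K$-equivalence} if its relative homology vanishes in degrees $\le K$. If we remove from a smooth stack a closed substack of codimension $\ge c$, then the inclusion of the complement is $(2c-1)$-connected.

By a {\it model} of a quotient stack $[Q/GL_p]$ we mean the variety $(Q\times V)/GL_p$, where $V$ is the space of $p\times p'$ matrices of rank $p$ and $p'$ is large. It is an open subset, with complement of large codimension, in a vector bundle over the stack. A morphism from a given variety to the stack lifts to a continuous map to the model if $p'$ is large enough.

By Atiyah and Bott \cite{AB}, the stack of bundles of rank $r$ and given degree on a curve $\Sigma$ is homotopy equivalent to a component of $\op{Map}(\Sigma,BGL_r)$, by means of the classifying map of the universal bundle. Let $\BB$ be the stack of bundles of rank $r$ on $C$ whose determinant is isomorphic to $L$. The determinant map to $\op{Pic}^d(C)$ becomes the projection of a product after a finite \'etale base change. Hence $\BB$ is homotopy equivalent to the covering of this component with the group $H^1(C,\Z)$. If the isomorphism $\det F\simeq L$ is included in the data, we get a $\Gm$-torsor over $\BB$, which is the classifying space of the connected group $\op{Map}(C,SU(r))$. So $\BB$ and this torsor are simply connected. The stable locus $\BB^s\subset\BB$ is isomorphic to $N\times B\Gm$, and its complement has codimension at least $(r-1)(g-1)+1\ge2$.

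\subsection{Balanced bundles}

We put $R_x=\PP^1\times\{x\}$ and denote by $\OO(1)$ the line bundle $\OO_S(C_t)$. Let $a=rb+\alpha$, where $b\ge1$ and $0\le\alpha<r$, and put $\beta=r-\alpha$. A bundle of rank $r$ and degree $a$ on $\PP^1$ is called {\it balanced} if it is isomorphic to
$$\OO(b+1)^{\alpha}\oplus\OO(b)^{\beta}\,.$$
A bundle on $S$ is called balanced if its restriction to a general $R_x$ is so.

Let $\Lambda=\OO(a)\boxtimes L$. We denote by $\YY_n$ the stack of balanced bundles of rank $r$ on $S$ with $c_2=n$ and determinant isomorphic to $\Lambda$. The stack $\widetilde{\YY}_n$ is defined in the same way, with only $c_1$ fixed. It is \'etale locally a product of $\YY_n$ and $\op{Pic}^d(C)$. A line bundle of negative degree on rulings admits no nonzero map from $\op{End}E$ if $E$ is balanced and that degree is $-2$. By Serre duality,
$$\op{Ext}^2(E,E(-R_{x_1}-\dots-R_{x_l}))=0\qquad(l\ge0)\,.$$
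Hence both stacks are smooth, and so is the map of restriction to any finite set of rulings.

Let ${\mathcal E}$ be a universal bundle on $N\times C$. The bundles on $S$ which restrict to points of $\BB^s$ on all fibres $C_t$ are the bundles $E=(f\times1)^*{\mathcal E}\otimes\OO(w)$, where $f:\PP^1\to N$. The bundle $f^*T_N$ is the first direct image of $\op{End}_0E$. By Riemann--Roch the degree of $f$ is
\begin{equation}\label{deg}
e=rn-(r-1)ad\,,
\end{equation}
and this identity holds for continuous $f$ as well. The pair $(a,n)$ determines $(e,w)$. Any $e$ is obtained from some $a$ in any given interval of length $r$. Finally, $f$ is $m$-free if and only if $H^2(S,\op{End}_0E(-m-1))=0$.

For a torsion-free sheaf $E_i$ of rank $r_i$ let $x_i$ and $y_i$ be its slopes on $R_x$ and $C_t$, and let $\Delta_i=x_iy_i-\op{ch}_2(E_i)/r_i$. We write $x_{ik}=x_i-x_k$ and $y_{ik}=y_i-y_k$. If $E$ has a filtration with factors $E_1,\dots,E_s$, where $E_1$ is the subsheaf, then
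\begin{equation}\label{disc}
r\Delta(E)=\sum_ir_i\Delta_i-\frac1r\sum_{i<k}r_ir_kx_{ik}y_{ik}\,.
\end{equation}
For fixed $a$ a bound on $\Delta(E)$ is the same as a bound on $n$.

The next lemma is the standard dimension count for Harder--Narasimhan strata (compare \cite{DL}, \cite{Yo}).

\begin{lmm}\label{strata}
Let ${\mathcal T}$ be an integral substack of a stack of bundles on $S$ with $\op{Ext}^2(E,E)=0$. Suppose that the general member of ${\mathcal T}$ has a filtration, varying algebraically, whose factors are torsion-free and satisfy $\op{Hom}(E_k,E_i\otimes\omega_S)=0$ for $k\le i$. Then
$$\op{codim}{\mathcal T}\ge\sum_{i<k}r_ir_k\bigl((1-x_{ik})(y_{ik}+g-1)+\Delta_i+\Delta_k\bigr)\,.$$
\end{lmm}

{\it Proof.} Consider the exact sequence of filtered $\op{Ext}$ groups
$$\op{Ext}^1_-(E,E)\to\op{Ext}^1(E,E)\to\op{Ext}^1_+(E,E)\to\op{Ext}^2_-(E,E)\,.$$
The last group vanishes by Serre duality. Tangent vectors to ${\mathcal T}$ at a general point come from the first group. So the codimension is at least $\dim\op{Ext}^1_+\ge-\sum_{i<k}\chi(E_i,E_k)$, and we apply Riemann--Roch. Fixing the determinant changes nothing, since $H^1(\OO_S)$ maps to zero in $\op{Ext}^1_+$. $\blacksquare$

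\subsection{Good bundles}

For a line bundle $M$ on $S$ we say that $E$ is {\it $M$-good} if there is no nonzero traceless map $E\to E\otimes M$. This is an open condition, and it persists if we subtract an effective divisor from $M$. If $D$ is a curve and $E$ is $\omega_S(D)$-good, then $H^2(\op{End}_0E(-D))=0$. Hence the restriction to $D$, on stacks of bundles with fixed determinant, is smooth at $E$.

We use the following theorem of Gieseker and Li \cite[Theorem 0.1]{GL}; see also O'Grady \cite{OG}. {\it Fix a polarized surface, the rank, the determinant, a line bundle $M$ and a number $c$. If $c_2$ is large, then the semistable sheaves which are not $M$-good form a set whose dimension is at most the expected dimension of the moduli space minus $c$.}

\begin{prp}\label{good}
Fix $a$, $M$ and $c$. For large $n$ the bundles which are not $M$-good have codimension at least $c$ in $\YY_n$.
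\end{prp}

{\it Proof.} Take the polarization $H=C_t+hR_x$, where $h\ge g$ is divisible by $r$. Then $\omega_S\cdot H<0$, and $\Lambda\cdot H=ah+d$ is prime to $r$, so that slope semistability and stability coincide. By the quoted theorem it suffices to show that the $H$-unstable locus has large codimension.

Apply Lemma \ref{strata} to the Harder--Narasimhan filtration. The slopes $u_i=y_i+hx_i$ decrease, and $\Delta_i\ge0$ by the Bogomolov inequality. A subsheaf of rank $\rho$ in a balanced bundle on $\PP^1$ has degree at most $\rho a/r+\rho(r-\rho)/r$. Put $\rho_l=r_1+\dots+r_l$. Summation by parts gives
$$\sum_{i<k}r_ir_kx_{ik}u_{ik}=r\sum_l(u_l-u_{l+1})\sum_{i\le l}r_i\Bigl(x_i-\frac ar\Bigr)
\le\sum_l(u_l-u_{l+1})\rho_l(r-\rho_l)\,.$$
The last sum equals $\sum_{i<k}r_ir_ku_{ik}$. Thus $Q=\sum_{i<k}r_ir_k(1-x_{ik})u_{ik}$ is non-negative. The codimension is at least
$$Q+\sum_ir_i\Delta_i+\sum_{i<k}r_ir_k(1-x_{ik})(g-1-hx_{ik})\,.$$
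If it is less than $c$, then $Q$, the $\Delta_i$ and the $x_{ik}$ are bounded. Since
$$-\sum_{i<k}r_ir_kx_{ik}y_{ik}\le Q+h\sum_{i<k}r_ir_kx_{ik}^2\,,$$
formula (\ref{disc}) shows that $n$ is bounded. $\blacksquare$

\subsection{Free curves are usually balanced}

\begin{prp}\label{free}
Fix $m\ge2$. For large $e$, the maps whose bundle on $S$ is not balanced have codimension at least $m$ in $\op{Rat}^m_e(N)$.
\end{prp}

{\it Proof.} Let ${\mathcal T}$ be a component of this locus of codimension less than $m$. We have to bound $e$. Let $E$ correspond to a general point of ${\mathcal T}$. The Harder--Narasimhan filtration on a general ruling extends to a filtration of $E$ by saturated subsheaves. The factor $E_i$ has generic splitting $\OO(x_i)^{r_i}$, where $x_1>\dots>x_s$ are integers and $x_{1s}\ge2$. We have $\Delta_i\ge0$, because $r_i\Delta_i=-\chi(E_i(-x_i-1))$ is the length of the first direct image of $E_i(-x_i-1)$ on $C$. Lemma \ref{strata} applies.

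For general $t$ put $\g_t=\op{End}_0(E|_{C_t})$, and let $\p_t\subset\g_t$ be the subbundle preserving the filtration. Choose general points $t_0,\dots,t_m$. By $m$-freeness the tangent space of $\op{Rat}^m_e(N)$ maps onto $\bigoplus_iH^1(\g_{t_i})$. The tangent space of ${\mathcal T}$ maps into the image of $\bigoplus_iH^1(\p_{t_i})$. It follows that $H^1(\g_t/\p_t)=0$ for general $t$.

For $u\ge1$ consider the quotient of $\g_t/\p_t$ whose graded pieces are $\op{Hom}(E_i,E_k)|_{C_t}$ with $x_{ik}\ge u$. Its $H^1$ vanishes, so its Euler characteristic $\chi_u$ is non-negative. The estimate of Lemma \ref{strata} gives
\begin{equation}\label{chi}
\sum_{u\ge2}\chi_u+\sum_ir_i\Delta_i<m\,.
\end{equation}

{\it Step 1.} We claim that $x_{1s}<2^{r^2+1}m$. Otherwise there is $u\ge m$ such that $2u\le x_{1s}$ and no $x_{ik}$ lies in $[u,2u)$. Then $\chi_u=\chi_{u+1}=\dots=\chi_{2u}$, and $\chi_u=0$ by (\ref{chi}). The condition $|x_{ik}|<u$ is an equivalence relation on the indices. It defines a coarser non-trivial filtration, with first term $E'$, whose stabilizer $\p'_t$ satisfies $H^\bullet(\g_t/\p'_t)=0$. The trace on $E'$ therefore gives a surjection
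$$\lambda_t:H^1(\g_t)\simeq H^1(\p'_t)\to H^1(C,\OO_C)\,.$$
A tangent vector to ${\mathcal T}$ deforms the line bundle $\det E'$ on $S$, and $H^1(\OO_S)=H^1(\OO_C)$. So its images under $\lambda_{t_0},\dots,\lambda_{t_m}$ are equal. These are $mg$ independent conditions, a contradiction.

{\it Step 2.} Put $\phi(z)=\op{sign}(z)\max(|z|-1,0)$ and
$$W_k=\sum_ir_i\phi(x_{ik})\,,\qquad Y_l=\sum_{i\le l}r_i(d/r-y_i)\,.$$
We have $Y_l>0$ for $l<s$, because $E|_{C_t}$ is stable. We have $W_{l+1}-W_l\ge1$, because $x_{1s}\ge2$. By (\ref{chi}) and Step 1 the sum
$$-\sum_{i<k}r_ir_k(x_{ik}-1)y_{ik}=\sum_{l<s}(W_{l+1}-W_l)Y_l$$
is bounded from above. So the $Y_l$, and with them the $y_i$, are bounded. By (\ref{disc}) and (\ref{deg}) so is $e$. $\blacksquare$

\subsection{Kronecker description}

A globally generated bundle $V$ of rank $r$ and degree $a$ on $\PP^1$ has the Beilinson resolution \cite{Be}
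$$0\to H^0(V(-1))\otimes\OO(-1)\to H^0(V)\otimes\OO\to V\to0\,.$$
Thus the stack of such bundles is $[O/GL_a\times GL_{a+r}]$. Here $O$ is the open subset of $\op{Hom}(\C^a,\C^{a+r})^2$ which consists of the pencils injective at every point of $\PP^1$. Its complement has codimension $r\ge2$.

Consequently, the bundles $E$ on $S$ which are globally generated on every ruling correspond to the triples $(A,A',\varphi)$. Here $A,A'$ are bundles on $C$ of ranks $a,a+r$, and $\varphi\in\op{Hom}(A,A')^2$ takes values in $O$ at all points of $C$. We have
$$\deg A=ad-n\,,\qquad\deg A'=\deg A+d\,.$$
In particular $\mu(A')-\mu(A)\to\infty$ as $n\to\infty$. Let ${\mathcal P}_n^\gamma$ be the stack of pairs $(A,A')$ of these ranks and degrees for which both bundles satisfy $\mu_{max}-\mu_{min}\le\gamma$. Let ${\mathcal Q}^\gamma_n$ be the stack of triples as above with $(A,A')\in{\mathcal P}_n^\gamma$. For fixed $\gamma$ and $j$ and large $n$, the spaces $\op{Hom}(A,A')$ form a vector bundle over ${\mathcal P}^\gamma_n$, and evaluation at any $j$ distinct points of $C$ is surjective.

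\begin{prp}\label{kron}
Fix $c$, and let $a\ge r(c+1)$. If $\gamma$ is large, and $n$ is large with respect to $\gamma$, then the complement of ${\mathcal Q}^\gamma_n\cap\widetilde{\YY}_n$ has codimension at least $c$ both in ${\mathcal Q}^\gamma_n$ and in $\widetilde{\YY}_n$.
\end{prp}

{\it Proof.} If a point of ${\mathcal Q}_n^\gamma$ is not balanced, then $\varphi$ takes values in a proper closed subset of $O$ at $c$ given points of $C$. This gives the first assertion.

The bundles on $\PP^1$ which are not globally generated have codimension at least $b\ge c+1$. Since restriction to a ruling is smooth, we may discard those $E\in\widetilde{\YY}_n$ which are not globally generated on some ruling. Consider the remaining $E$ for which $A$ and $A'$ have given Harder--Narasimhan types.

Let $M$ be the Kronecker module $(A_x,A'_x,\varphi(x))$ at a general point $x$. It is the rigid module $P_{b+1}^\alpha\oplus P_b^\beta$, where $P_k=(H^0(\OO(k-1)),H^0(\OO(k)))$ is preprojective. The parts of $A$ and $A'$ of slopes $\ge\mu$ give a submodule $M^\mu\subset M$, of dimension vector $(z(\mu),z'(\mu))$. Below $O(1)$ denotes a quantity bounded in terms of $a,r,d,g,c$. The strata of $A$ and $A'$ have codimensions
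$$\int z(a-z)\,d\mu+O(1)\,,\qquad\int z'(a+r-z')\,d\mu+O(1)\,.$$
Tensor products of semistable bundles are semistable, and a semistable bundle of slope $\mu$ has $h^1\le\op{rk}\cdot(\max(-\mu,0)+g)$. Hence
$$h^1(A^*\otimes A')\le\int z(a+r-z')\,d\mu+O(1)\,.$$
The dimension of $\widetilde{\YY}_n$ is $2\chi(A,A')-\chi(A,A)-\chi(A',A')$. So our locus has codimension at least
$$\int\chi(M^\mu,M/M^\mu)\,d\mu-O(1)\,,$$
where $\chi$ is the Euler form of the Kronecker quiver. The group $\op{Ext}^1(M^\mu,M/M^\mu)$ is a quotient of $\op{Ext}^1(M,M)=0$. Therefore the integrand equals $\dim\op{Hom}(M^\mu,M/M^\mu)$.

If it vanishes, then $M^\mu$ contains the image of every map $M^\mu\to M$. Now $M^\mu$ is a sum of modules $P_k$ with $k\le b+1$. The images of all maps $P_k\to M$ span $(0,A'_x)$ for $k=0$, the whole $M$ for $1\le k\le b$, and $P_{b+1}^\alpha$ for $k=b+1$. For $\alpha>0$ the sum of $(0,A'_x)$ and $P_{b+1}^\alpha$ maps non-trivially to its quotient. So $M^\mu$ is one of
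$$0\,,\qquad M\,,\qquad(0,A'_x)\,,\qquad P_{b+1}^\alpha\,.$$
Suppose that the codimension is less than $c$. Then $M^\mu$ is in this list outside a set of length $O(1)$.

Assume that $\alpha>0$ and $M^\mu=P_{b+1}^\alpha$ on an interval with ends $\mu_0\le\mu_1$. Then $(0,A'_x)$ does not occur, being incomparable with $P_{b+1}^\alpha$. We get
$$d=\alpha\mu_1+\beta\mu_0+O(1)\,,\qquad\deg A=\alpha(b+1)\mu_1+\beta b\mu_0+O(1)=bd+\alpha\mu_1+O(1)\,.$$
Since $\mu_1\ge d/r-O(1)$, this is impossible for large $n$. In the remaining case $\mu_{max}-\mu_{min}=O(1)$ for both $A$ and $A'$. $\blacksquare$

\section{Complements of discriminants}

\subsection{A comparison principle}

The argument of this subsection is Vassiliev's simplicial resolution \cite{Va}, truncated as in Mostovoy \cite{Mo}; compare also Aumonier \cite{Au}. We arrange it so that it is functorial for arbitrary continuous maps.

Let $\Sigma$ be a compact Riemann surface and let $\op{Conf}_j$ be the space of ordered $j$-tuples of distinct points of $\Sigma$. A {\it family} is a space $X$ together with a closed subset $Z\subset X\times\Sigma$. A morphism of families is a continuous map under which these subsets correspond by pull-back. We put
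$$U(X)=\{x\,|\,Z_x=\emptyset\}\,,\qquad Z^{(j)}=\{(x,t)\in X\times\op{Conf}_j\,|\,t_1,\dots,t_j\in Z_x\}\,.$$
For a closed subset $A\subset P$ we abbreviate the pair $(P,P\setminus A)$ to $(P|A)$. In particular $(X\times\op{Conf}_0|Z^{(0)})$ is just $X$. Fix $J\ge1$. We consider families of two kinds:

a) $X$ is an open subset of an oriented semi-algebraic manifold on which $Z$ is semi-algebraic, and $Z^{(J+1)}$ has real codimension at least $4(J+1)$;

b) $X$ is an open subset of $\op{Map}(\Sigma,Y)$, where $Y$ is a smooth quasi-projective variety, and $Z$ is the preimage under evaluation of a closed subvariety of codimension at least two.

\begin{prp}\label{vas}
Let $X\to X'$ be a morphism between families of these kinds. Take homology with coefficients in a local system on $X'$. If the map of pairs $(X\times\op{Conf}_j|Z^{(j)})\to(X'\times\op{Conf}_j|Z'^{(j)})$ is a $4J$-equivalence for $0\le j\le J$, then $U(X)\to U(X')$ is a $(J-1)$-equivalence.
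\end{prp}

{\it Proof.} Choose a real algebraic embedding $\Sigma\subset\R^\nu$ such that the first order neighbourhoods of any $2J$ points are affinely independent. For $j\le J$ the open simplices with $j$ vertices on $\Sigma$ are then disjoint. They sweep out a submanifold $T_j$ of dimension $3j-1$, which fibres over $\op{Conf}_j/S_j$. Let $G_j\subset X\times\R^\nu$ be the closed set of pairs $(x,v)$ such that $v$ lies in the convex hull of at most $j$ points of $Z_x$. Put $\delta=X\setminus U(X)$, and let $B$ be a closed ball containing $\Sigma$. There is a natural map
\begin{equation}\label{res}
H_i(X|\delta)\simeq H_{i+\nu}(X\times\R^\nu|\delta\times B)\to H_{i+\nu}(X\times\R^\nu|G_J)\,.
\end{equation}

{\it Step 1.} We show that (\ref{res}) is an isomorphism for $i\le J$. In case a) let $D=\dim_\R X$. By Poincar\'e duality (\ref{res}) is the pull-back $H^{D-i}_c(\delta)\to H_c^{D-i}(G_J)$ along the proper map $G_J\to\delta$. Let $\delta'$ be the closure of the set of $x$ with $\#Z_x>J$. Over $\delta\setminus\delta'$ the fibres are closed simplices. We have $\dim Z^{(J+1)}\le D-2(J+1)$. Hence $\delta'$ and its preimage in $G_J$ have dimension at most $D-2(J+1)+J-1=D-J-3$. The assertion follows.

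In case b) embed $Y$ in a Euclidean space and replace it by a semi-algebraic tubular neighbourhood. This does not change the homotopy types of the pairs in (\ref{res}), and $X$ becomes an open subset of a Banach space. The polynomial maps of bounded degree form finite-dimensional subspaces with dense union. By a theorem of Palais \cite{Pa}, the homology of any open set is the direct limit of the homology of its intersections with these subspaces; the same holds after multiplying by $\R^\nu$. On polynomials of large degree, evaluation at $J+1$ distinct points is surjective. So the intersections are families of kind a), and we pass to the limit.

{\it Step 2.} We have $G_j\setminus G_{j-1}=G_j\cap(X\times T_j)$. By excision and the Thom isomorphism for $T_j\subset\R^\nu$,
$$H_{i+\nu}\bigl((X\times\R^\nu)\setminus G_{j-1}\,|\,G_j\setminus G_{j-1}\bigr)\simeq H_{i+3j-1}\bigl(X\times\op{Conf}_j/S_j\,|\,Z^{(j)}/S_j\bigr)\,,$$
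where the coefficients on the right are twisted by the sign representation. This isomorphism is natural in $X$. As $S_j$ acts freely, our hypothesis passes to the quotients with twisted coefficients. By induction on $j$, the map of pairs $(X\times\R^\nu|G_J)\to(X'\times\R^\nu|G'_J)$ is a $(J+\nu)$-equivalence. By Step 1 the map $(X,U(X))\to(X',U(X'))$ is a $J$-equivalence. So is $X\to X'$, and the Proposition follows. $\blacksquare$

\subsection{Homology of the stack of balanced bundles}

A bundle on $S$ gives a map $S^2\to\BB$. The components of $\op{Map}(S^2,\BB)$ are labelled by the pairs $(a,n)$.

\begin{thm}\label{AJ}
Fix $K$. If $a$ is large, and $n$ is large with respect to $a$, then the map from $\YY_n$ to the corresponding component of $\op{Map}(S^2,\BB)$ is a $K$-equivalence over $\Z$.
\end{thm}

{\it Proof.} Let $\widetilde{\MM}$ be the corresponding component of $\op{Map}(S,BGL_r)$. The determinant gives a homomorphism $\pi_1(\widetilde{\MM})\to H^1(C,\Z)$. Up to homotopy, our map is the map of $H^1(C,\Z)$-coverings induced by $\widetilde{\YY}_n\to\widetilde{\MM}$. So it suffices to prove that the latter is a $K$-equivalence with coefficients in the group ring of $H^1(C,\Z)$. By Proposition \ref{kron} we may replace $\widetilde{\YY}_n$ by ${\mathcal Q}^\gamma_n$ with large $\gamma$.

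Let $P$ be a model of ${\mathcal P}^\gamma_n$, and let $X\to P$ be the vector bundle with fibre $\op{Hom}(A,A')^2$. Let $G$ be a product of two Grassmannians approximating $B(GL_a\times GL_{a+r})$. Let $Y\to G$ be the vector bundle with fibre $\op{Hom}(\C^a,\C^{a+r})^2$, and let $Y^\circ\subset Y$ correspond to $O$. A classifying map for $(A,A')$ gives a map from $P$ to a component $P'$ of $\op{Map}(C,G)$. By \cite{AB} it is as highly connected as we like if $\gamma$ is large. It is covered by a map from $X$ to the preimage $X'\subset\op{Map}(C,Y)$ of $P'$. The local system comes from $P'$, by means of $\det A'\otimes\det A^{-1}$.

With $\Sigma=C$ and $Z$ the preimage of $Y\setminus Y^\circ$, this is a morphism from a family of kind a) to one of kind b), provided $n$ is large. Evaluation at $j\le J$ points is a surjection of vector bundles on both sides. Hence the two pairs in Proposition \ref{vas} are homotopy equivalent to a bundle of pairs over $P'\times\op{Conf}_j$ and its pull-back to $P\times\op{Conf}_j$. So the hypothesis holds, and $U(X)\to U(X')$ is a $(J-1)$-equivalence.

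Now $U(X)$ is a model of ${\mathcal Q}_n^\gamma$. The variety $Y^\circ$ is a model of the stack of globally generated bundles on $\PP^1$, whose complement in the stack of all bundles has codimension at least $b$. By \cite{AB}, for large $a$ the map from $Y^\circ$ to a component of $\op{Map}(S^2,BGL_r)$ is highly connected. Therefore so is $U(X')\to\widetilde{\MM}$. $\blacksquare$

\section{Hecke correspondences and equidistribution}

\subsection{Recollection on perverse sheaves}

Let $\kk$ be a field. We consider complexes of sheaves of $\kk$-vector spaces which are bounded below and have constructible cohomology. On a smooth stack we shift the perverse $t$-structure so that local systems placed in degree zero are perverse. Then smooth pull-back is $t$-exact. We need the following facts from \cite{BBD}. They are local in the smooth topology, and so hold on stacks.

\begin{itemize}
\item[P1)] If $\KK\in{}^pD^{\ge i}$, then the cohomology sheaves of $\KK$ vanish in degrees $<i$. Its cohomology with support in a closed substack of codimension $\ge c$ vanishes in degrees $<i+c$.
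\item[P2)] Let $f$ be smooth, representable and of finite type. Then $Rf_*$ preserves ${}^pD^{\ge0}$. Suppose that $f$ is surjective with connected fibres, and let ${\mathcal F}$ be perverse. Then $f^*\,{}^pH^0(Rf_*{\mathcal F})$ is a subobject of ${\mathcal F}$, and every perverse subobject of a pull-back is a pull-back (loc. cit., 4.2.5--4.2.6).
\item[P3)] Local systems form a Serre subcategory of the category of perverse sheaves.
\end{itemize}

We call $\KK$ {\it $K$-acyclic} if its global cohomology vanishes in degrees $\le K$. By P1), for $\KK\in{}^pD^{\ge-1}$ this property is not affected by removing a closed substack of codimension $\ge K+3$. By the Gysin sequence it is equivalent to the same property of the pull-back to a torsor under a torus. It also descends from a projective bundle.

\subsection{Bundles on a grid}

Fix distinct points $t_1,\dots,t_j\in\PP^1$, where $j\ge2$, and distinct points $x_1,x_2,\dots\in C$. Put $R_l=R_{x_l}$ and
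$$D_l=C_{t_1}\cup\dots\cup C_{t_j}\cup R_1\cup\dots\cup R_l\,,\qquad\Lambda_l=\Lambda(-R_1-\dots-R_l)\,.$$
Let $\NN_l$ be the stack of bundles $G$ of rank $r$ on the nodal curve $D_l$ which are balanced on $R_1,\dots,R_l$ and are endowed with an isomorphism $\det G\simeq\Lambda_l|_{D_l}$. Thus $\NN_0$ is a torsor under $\Gm^j$ over $\BB^j$.

Let $V=\OO(b+1)^\alpha\oplus\OO(b)^\beta$. Its group $\op{SAut}V$ of automorphisms of determinant one is connected, and embeds in $SL_r^j$ by evaluation at the $t_i$. Restriction to the curves $C_{t_i}$ makes $\NN_l$ a fibre bundle over a simply connected stack, with fibre $(SL_r^j/\op{SAut}V)^l$. Hence $\NN_l$ is smooth and simply connected.

We call a subbundle $v\simeq\OO(b)$ of $V$ {\it admissible} if it is not contained in $\OO(b+1)^\alpha$. Such a subbundle is a direct summand. The admissible subbundles form the connected variety $\PP^{2\alpha+\beta-1}\setminus\PP^{2\alpha-1}$, on which $\op{SAut}V$ acts transitively. For two general ones we have $v(t_i)\ne v'(t_i)$ for all $i$.

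Let $\HH_l$ be the stack of pairs $(G,v)$, where $G\in\NN_l$ and $v\subset G|_{R_l}$ is admissible. There is a diagram
$$\NN_l\stackrel{p}{\longleftarrow}\HH_l\stackrel{q}{\longrightarrow}\NN_{l-1}\,.$$
The map $p$ forgets $v$. The map $q$ restricts $G$ to $D_{l-1}$ and enlarges it at each point $(t_i,x_l)$ by allowing a simple pole in the direction $v(t_i)$.

Both maps are fibre bundles with smooth connected fibres. This is clear for $p$. A point of $q^{-1}(G^+)$ is given by a hyperplane in each of the $j$ fibres $G^+_{(t_i,x_l)}$, which defines a subsheaf with a marked line at each of these points, together with gluing isomorphisms to $V$ which preserve the determinant and send the marked lines to the $v(t_i)$. The gluing isomorphisms form a torsor under a product of parabolic subgroups of $SL_r$. They are taken modulo the free action of the stabilizer of $v$ in $\op{SAut}V$.

\begin{lmm}\label{conn}
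Let $O\subset\NN_{l-1}$ and $O'\subset\NN_l$ be non-empty open substacks such that $q^{-1}(O)=p^{-1}(O')$. Then $O=\NN_{l-1}$ and $O'=\NN_l$.
\end{lmm}

{\it Proof.} Let $z$ be a coordinate at $x_l$. Call two lattices in $\C((z))^r$ with the same determinant {\it adjacent} if their intersection has colength one in each. Suppose that two points of $\NN_{l-1}$ are identified outside the $j$ points $(t_i,x_l)$, and are given by adjacent lattices at every one of these points. Their intersection has two distinct marked lines at each point. Glue $V$ to it in such a way that these lines go to $v(t_i)$ and $v'(t_i)$, for a general pair $v,v'$. We obtain $G\in\NN_l$ such that the two given points are $q(G,v)$ and $q(G,v')$. So if one of them is in $O$, then so is the other.

The graph of adjacency is connected, because $SL_r(\C((z)))$ is generated by $SL_r(\C[[z]])$ and $\op{diag}(z,z^{-1},1,\dots,1)$. Every edge lies in a triangle. Hence any two lattices are joined by paths of all sufficiently large lengths. We conclude that $O$ is stable under arbitrary changes of the $j$ lattices which preserve determinants.

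It remains to see that any two points of $\NN_{l-1}$ are isomorphic outside these $j$ points, compatibly with determinants. Choose isomorphisms on $R_1,\dots,R_{l-1}$. On the affine curve $C\setminus\{x_l\}$ a bundle is the sum of a trivial bundle and its determinant. Products of elementary automorphisms of such a bundle take any prescribed values in $SL_r$ at $x_1,\dots,x_{l-1}$. So the chosen isomorphisms extend to each punctured curve $C_{t_i}$. $\blacksquare$

The last paragraph is the usual uniformization of the stack of bundles, see \cite{DS}. We now define the Hecke functors $T_l=Rp_*q^*$.

\begin{prp}\label{gap}
Let $\KK\in{}^pD^{\ge-1}(\NN_0)$ be $K$-acyclic. For $l\ge K+2$ the cohomology sheaves of $T_l\cdots T_1\KK$ vanish in degrees $\le K$.
\end{prp}

{\it Proof.} {\it Step 1.} Let ${\mathcal F}$ be any perverse sheaf on $\NN_{l-1}$. We claim that ${\mathcal F}'={}^pH^0(T_l{\mathcal F})$ is a local system. By P2) the sheaf $p^*{\mathcal F}'$ is a subobject of $q^*{\mathcal F}$, and hence equals $q^*{\mathcal F}''$ for some perverse sheaf ${\mathcal F}''$. Let $O'$ and $O$ be the largest open substacks on which ${\mathcal F}'$ and ${\mathcal F}''$ are local systems. They are non-empty, and their formation commutes with smooth pull-back. So Lemma \ref{conn} applies.

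{\it Step 2.} Say that a complex has {\it level} $\ge i$ if its perverse cohomology sheaves in degrees $<i$ are local systems. Let ${\mathcal G}$ on $\NN_{l-1}$ have level $\ge i$. The cohomology sheaves of ${}^p\tau_{<i}{\mathcal G}$ are constant, and $p$ is a fibre bundle. So those of $T_l\,{}^p\tau_{<i}{\mathcal G}$ are local systems. The complex $T_l\,{}^p\tau_{\ge i}{\mathcal G}$ lies in ${}^pD^{\ge i}$, and its $i$-th perverse cohomology is a local system by Step 1. By P3) the complex $T_l{\mathcal G}$ has level $\ge i+1$.

{\it Step 3.} Thus $T_l\cdots T_1\KK$ has level $\ge l-1\ge K+1$. By P1) its cohomology sheaves in degrees $\le K$ are local systems, hence constant. On the other hand, the sheaves $R^iq_*\kk$ are constant, so that $q^*$ and $T_l$ preserve $K$-acyclicity. If one of these cohomology sheaves were nonzero, the lowest one would give a nonzero global cohomology class of degree $\le K$. $\blacksquare$

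\subsection{The equidistribution theorem}

For $t=(t_1,\dots,t_j)\in\op{Conf}_j(\PP^1)$ let $\rho_t:\YY_n\to\BB^j$ be the restriction to the fibres $C_{t_i}$.

\begin{thm}\label{equi}
Fix $a$, $j$ and $K$. There is $n_0$ such that for $n\ge n_0$ the following holds, for all $t$ and all fields $\kk$. Let $\XX\subset\YY_n$ be an open substack on which $\rho_t$ is smooth and whose complement has codimension at least $K+3$. If $\KK\in{}^pD^{\ge-1}(\BB^j)$ is $K$-acyclic, then $\rho_t^*\KK$ is $K$-acyclic on $\XX$.
\end{thm}

{\it Proof.} By P1) the conclusion does not depend on the choice of $\XX$. For $j=1$ we may add a second point and pull $\KK$ back to $\BB^2$, so we assume $j\ge2$. We include an isomorphism $\det E\simeq\Lambda$ in the data, and regard $\KK$ as a complex on $\NN_0$. These changes are torsors under tori, and do not affect acyclicity.

{\it Step 1.} Fix a set $I_0$ of $2K+4$ points of $C$ and put
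$$M=\omega_S\Bigl(jC_t+2\sum_{x\in I_0}R_x\Bigr)\,.$$
By Proposition \ref{good}, for large $n$ we may take for $\XX$ the locus of $M$-good bundles. For $I\subset I_0$ let $\XX^I\subset\XX$ consist of the bundles which are balanced on $R_x$ for all $x\in I$. Restriction to these rulings is smooth. Hence the union of the $\XX^I$ with $\#I\ge K+2$ has complement of codimension at least $K+3$. By the Mayer--Vietoris spectral sequence it suffices to prove $K$-acyclicity on each $\XX^I$, where $I=\{x_1,\dots,x_l\}$ and $l\ge K+2$.

{\it Step 2.} Let $E$ be a bundle on $S$ which is balanced on a ruling $R$. The surjections $E|_R\to\OO_R(b)$ up to scalars form a projective space $\PP^{\beta-1}$. Let $E^-\subset E$ be the kernel of the map to $\OO_R(b)$. Since $R$ has trivial normal bundle, $E^-|_R$ is an extension of $\OO(b+1)^\alpha\oplus\OO(b)^{\beta-1}$ by a subbundle $v\simeq\OO(b)$. This extension splits. So $E^-$ is balanced on $R$ and $v$ is admissible. Conversely, such a pair $(E^-,v)$ determines $E$ as the preimage of $v$ in $E^-(R)$. This $E$ is balanced on $R$ for the same reason.

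Perform such modifications along $R_1,\dots,R_l$. Let $\XX^-$ be the stack of $\omega_S(D_l)$-good bundles $E^-$ which are balanced on these rulings and have determinant $\Lambda_l$ and the resulting value of $c_2$. The restriction $\sigma:\XX^-\to\NN_l$ is smooth. Let $\pi:\HH\to\XX^-$ be the stack of choices of admissible $v_1,\dots,v_l$. We have
$$\HH=\XX^-\times_{\NN_l}\HH_l\times_{\NN_{l-1}}\HH_{l-1}\times\dots\times_{\NN_1}\HH_1\,.$$
The map $\rho:\HH\to\NN_0$ given by the last factor is the restriction of $E$ to $D_0$, and it is smooth. By smooth base change,
$$R\pi_*\rho^*\KK\simeq\sigma^*T_l\cdots T_1\KK\,.$$
By Proposition \ref{gap} the complex $\rho^*\KK$ is $K$-acyclic on $\HH$.

{\it Step 3.} In terms of $E$, the stack $\HH$ is open in a $(\PP^{\beta-1})^l$-bundle over the stack of those $E$ which are balanced on $R_1,\dots,R_l$. It contains the whole bundle over $\XX^I$. Indeed, we have $E(-R_1-\dots-R_l)\subset E^-\subset E$, so that $E^-$ is $\omega_S(D_l)$-good whenever $E$ is $M$-good. The rest of $\HH$ has codimension at least $K+3$. Therefore $\rho^*\KK$ is $K$-acyclic on the bundle over $\XX^I$, and hence on $\XX^I$. $\blacksquare$

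\section{Proof of the main theorem}

Fix $K$ and $m\ge K+\dim N+2$. Put
$$J=K+2\dim N+4\,,\qquad K'=4J\,,\qquad c=K'+m+3\,.$$
Let $a_0$ be large. Given $e$, choose $a\in[a_0,a_0+r)$ and $n$ which satisfy (\ref{deg}). There are only $r$ values of $a$, and $n\to\infty$ as $e\to\infty$.

By Propositions \ref{good} and \ref{kron}, for large $e$ there is an open quotient substack $\XX\subset\YY_n$ of finite type, with complement of codimension at least $c$, which consists of $\omega_S(J+m+2)$-good bundles. On $\XX$ the restriction to any $J+2$ or fewer fibres $C_t$ is smooth. The points of $\XX$ which are stable on all fibres give $m$-free maps.

Let $X$ be a model of $\XX$. Let $Y$ be a model of a large open quotient substack of $\BB$ which contains $\BB^s$ and the image of $X\times\PP^1$. Lift the map $X\times\PP^1\to\BB$ to a continuous map to $Y$. We obtain a map from $X$ to a component $\MM$ of $\op{Map}(S^2,Y)$. By Theorem \ref{AJ} it is a $K'$-equivalence. We fix an arbitrary field of coefficients $\kk$. None of the bounds on $e$ will depend on it.

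{\it Step 1.} Let $1\le j\le J+1$ and let $\Omega\subset\op{Conf}_j(\PP^1)$ be a smooth subvariety. We have maps
$$\rho:X\times\Omega\to\BB^j\,,\qquad\op{ev}:\MM\times\Omega\to\BB^j\,.$$
For a complex ${\mathcal G}$ on $\BB^j$ there is a pull-back map
$$\theta({\mathcal G}):R\Gamma(\MM\times\Omega,\op{ev}^*{\mathcal G})\to R\Gamma(X\times\Omega,\rho^*{\mathcal G})\,.$$
Call ${\mathcal G}$ {\it correct} if the homotopy fibre of $\theta({\mathcal G})$ has no cohomology in degrees $\le K'$. Correct complexes are closed under extensions. The complexes $\kk[-i]$ with $i\ge0$ are correct, since $X\to\MM$ is a $K'$-equivalence.

We claim that every $K'$-acyclic $\KK\in{}^pD^{\ge-1}(\BB^j)$ is correct, because both sides of $\theta(\KK)$ vanish in degrees $\le K'$.

On the left, $\op{ev}$ factors through a locally trivial fibration over the simply connected manifold $Y^j$. The pull-back of $\KK$ to $Y^j$ is $K'$-acyclic by P1). The vanishing follows from the Leray spectral sequence.

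On the right, let ${\mathcal F}$ be the direct image of $\rho^*\KK$ on $\Omega$. It is constructible. Since $\rho$ and all the maps $\rho_t$ are smooth, its costalk at $t$ is $R\Gamma(X,\rho_t^*\KK)[-2\dim\Omega]$. By Theorem \ref{equi} all the costalks lie in degrees $>K'+2\dim\Omega$. By Verdier duality ${\mathcal F}$ lies in degrees $>K'$.

{\it Step 2.} Let $\iota:W\to\BB^j$ be an open embedding. We claim that $R\iota_*\kk$ is correct. Start with $\KK=R\iota_*\kk\in{}^pD^{\ge0}$. If $i\le K'$ is the lowest degree in which $\KK$ has global cohomology, replace $\KK$ by the cone of the map
$$H^i(\BB^j,\KK)\otimes\kk[-i]\to\KK\,.$$
The cone lies in ${}^pD^{\ge-1}$. Since $H^1(\BB^j,\kk)=0$, it has no global cohomology in degrees $\le i$. After finitely many steps we reach a $K'$-acyclic complex. So $R\iota_*\kk$ is an iterated extension of correct complexes.

Both $\rho^*$ and $\op{ev}^*$ commute with $R\iota_*$. Therefore
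\begin{equation}\label{open}
\rho^{-1}(W)\to\op{ev}^{-1}(W)
\end{equation}
is a $K'$-equivalence.

{\it Step 3.} Let $N'$ be either $N$ or $N\setminus\{y\}$, and put $\BB'=N'\times B\Gm\subset\BB$. Let $X'\subset X$ and $\MM'\subset\MM$ be the open subsets on which the value at $\infty\in\PP^1$ lies in $\BB'$. We regard them as families over $\Sigma=\PP^1$, with $Z$ the preimage of the unstable locus ${\mathcal Z}=\BB\setminus\BB^s$. The family $\MM'$ is of kind b). The family $X'$ is of kind a), because ${\mathcal Z}$ has codimension at least two and restriction to $J+1$ fibres is smooth.

The sets $Z^{(j)}$ contain no configuration which includes $\infty$. So by excision we may replace $\op{Conf}_j(\PP^1)$ by $\op{Conf}_j(\C)$ in Proposition \ref{vas}. For $0\le j\le J$ apply (\ref{open}) to
$$\Omega=\{\infty\}\times\op{Conf}_j(\C)\,,\qquad W=\BB'\times\BB^j\quad\mbox{and}\quad W=\BB'\times(\BB^j\setminus{\mathcal Z}^j)\,.$$
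This verifies the hypothesis of Proposition \ref{vas}. Hence $U(X')\to U(\MM')$ is a $(J-1)$-equivalence.

{\it Step 4.} Let ${\mathcal R}'\subset\op{Rat}^m_e(N)$ and ${\mathcal M}'\subset\op{Map}_e(S^2,N)$ be defined by the condition $f(\infty)\in N'$. Recall that $\BB^s=N\times B\Gm$ and that $(a,n)$ determines $(e,w)$. So $U(\MM')$ maps to ${\mathcal M}'\times B\Gm$ by a highly connected map. Similarly, $U(X')$ is a model of ${\mathcal R}''\times B\Gm$, where ${\mathcal R}''\subset{\mathcal R}'$ is the open set of maps whose bundle lies in $\XX$. Under these identifications the map of Step 3 is the product of the inclusion ${\mathcal R}''\to{\mathcal M}'$ and the identity of $B\Gm$. Thus this inclusion is a $(J-1)$-equivalence.

By Proposition \ref{free} and the choice of $\XX$, the complement of ${\mathcal R}''$ in the smooth variety ${\mathcal R}'$ has codimension at least $m$. Since $2m-1\ge J-1$, the inclusion ${\mathcal R}'\to{\mathcal M}'$ is a $(J-1)$-equivalence over every field. Hence it is a $(J-2)$-equivalence over $\Z$. For $N'=N$ this is the assertion about $\op{Rat}^m_e(N)$.

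Evaluation at $\infty$ is a submersion on $\op{Rat}_e^m(N)$ and a fibre bundle on $\op{Map}_e(S^2,N)$. For $N'=N\setminus\{y\}$ the Thom isomorphism gives
$$H_i(\op{Rat}^m_e(N,y))\simeq H_{i+2\dim N}(\op{Rat}^m_e(N),{\mathcal R}')\,,$$
$$H_i(\Omega^2_e(N,y))\simeq H_{i+2\dim N}(\op{Map}_e(S^2,N),{\mathcal M}')\,,$$
compatibly with the inclusions. The map of pairs on the right is a $(J-2)$-equivalence, and $J-2=K+2\dim N+2$. This proves the assertion about based maps. Theorem \ref{main} is proved. $\blacksquare$

\addcontentsline{toc}{section}{References}

\begin{thebibliography}{XX}

\bibitem{AB} M.~Atiyah, R.~Bott, {\it The Yang--Mills equations over Riemann surfaces}, Phil. Trans. Roy. Soc. London A {\bf 308}, 1983.

\bibitem{Au} A.~Aumonier, {\it An h-principle for complements of discriminants}, preprint, 2021.

\bibitem{Be} A.~Beilinson, {\it Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. {\bf 12}, 1978.

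\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, {\it Faisceaux pervers}, Ast\'erisque {\bf 100}, 1982.

\bibitem{BHMM} C.~Boyer, J.~Hurtubise, B.~Mann, R.~J.~Milgram, {\it The topology of the space of rational maps into generalized flag manifolds}, Acta Math. {\bf 173}, 1994.

\bibitem{BHM} C.~Boyer, J.~Hurtubise, R.~J.~Milgram, {\it Stability theorems for spaces of rational curves}, Internat. J. Math. {\bf 12}, 2001.

\bibitem{BS} T.~Browning, W.~Sawin, {\it A geometric version of the circle method}, Ann. of Math. {\bf 191}, 2020.

\bibitem{Ca} A.-M.~Castravet, {\it Rational families of vector bundles on curves}, Internat. J. Math. {\bf 15}, 2004.

\bibitem{COU} L.~Clozel, H.~Oh, E.~Ullmo, {\it Hecke operators and equidistribution of Hecke points}, Invent. Math. {\bf 144}, 2001.

\bibitem{CJS} R.~Cohen, J.~Jones, G.~Segal, {\it Stability for holomorphic spheres and Morse theory}, Contemp. Math. {\bf 258}, 2000.

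\bibitem{DLTT} R.~Das, B.~Lehmann, S.~Tanimoto, P.~Tosteson, {\it Homological stability and Manin's conjecture}, preprint, 2025.

\bibitem{DT} R.~Das, P.~Tosteson, {\it Homology of spaces of curves on blowups}, preprint, 2024.

\bibitem{DL} J.-M.~Dr\'ezet, J.~Le Potier, {\it Fibr\'es stables et fibr\'es exceptionnels sur $\PP_2$}, Ann. Sci. \'Ecole Norm. Sup. {\bf 18}, 1985.

\bibitem{DS} V.~Drinfeld, C.~Simpson, {\it $B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. {\bf 2}, 1995.

\bibitem{GL} D.~Gieseker, J.~Li, {\it Moduli of high rank vector bundles over surfaces}, J. Amer. Math. Soc. {\bf 9}, 1996.

\bibitem{Gu} M.~Guest, {\it The topology of the space of rational curves on a toric variety}, Acta Math. {\bf 174}, 1995.

\bibitem{HM} J.~Hurtubise, R.~J.~Milgram, {\it The Atiyah--Jones conjecture for ruled surfaces}, J. Reine Angew. Math. {\bf 466}, 1995.

\bibitem{Ki} F.~Kirwan, {\it On spaces of maps from Riemann surfaces to Grassmannians and applications to the cohomology of moduli of vector bundles}, Ark. Mat. {\bf 24}, 1986.

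\bibitem{Mo} J.~Mostovoy, {\it Truncated simplicial resolutions and spaces of rational maps}, Quart. J. Math. {\bf 63}, 2012.

\bibitem{MT} Y.~Mustopa, M.~Teixidor i Bigas, {\it Rational curves on moduli spaces of vector bundles}, preprint, 2020.

\bibitem{NR1} M.~S.~Narasimhan, S.~Ramanan, {\it Moduli of vector bundles on a compact Riemann surface}, Ann. of Math. {\bf 89}, 1969.

\bibitem{NR2} M.~S.~Narasimhan, S.~Ramanan, {\it Deformations of the moduli space of vector bundles over an algebraic curve}, Ann. of Math. {\bf 101}, 1975.

\bibitem{OG} K.~O'Grady, {\it Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. {\bf 123}, 1996.

\bibitem{Pa} R.~Palais, {\it Homotopy theory of infinite dimensional manifolds}, Topology {\bf 5}, 1966.

\bibitem{Pe} E.~Peyre, {\it Libert\'e et accumulation}, Doc. Math. {\bf 22}, 2017.

\bibitem{Ra} S.~Ramanan, {\it The moduli spaces of vector bundles over an algebraic curve}, Math. Ann. {\bf 200}, 1973.

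\bibitem{Se} G.~Segal, {\it The topology of spaces of rational functions}, Acta Math. {\bf 143}, 1979.

\bibitem{Va} V.~Vassiliev, {\it Complements of discriminants of smooth maps: topology and applications}, Amer. Math. Soc., 1992.

\bibitem{Yo} K.~Yoshioka, {\it The Betti numbers of the moduli space of stable sheaves of rank 2 on a ruled surface}, Math. Ann. {\bf 302}, 1995.

\end{thebibliography}
\end{document}
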